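\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\title[The Epstein zeta function of stable lattices]
{The Epstein zeta function of stable lattices in the critical strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Eisenberg, Regev and Stephens-Davidowitz showed that $\Z^n$ has the largest Epstein zeta function among stable lattices in the region of convergence $s>n/2$. We prove this for the analytic continuation at every positive $s\neq n/2$, in every dimension. As a consequence, the cubical torus has the smallest determinant of the Laplacian among stable flat tori.
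\end{abstract}

\maketitle

\section{Introduction}

In \cite{RS}, Regev and Stephens-Davidowitz proved a converse to Minkowski's theorem: a lattice without dense sublattices has few short vectors. The essential case is that of a \emph{stable} lattice, which has determinant $1$ and no sublattice of determinant less than $1$. Short vectors are counted by the theta function $\Theta_L(t)=\sum_{x\in L}e^{-t|x|^2}$, whose logarithm at $t=\pi$ is the size function $h^0$ of \cite{GS}. They asked whether the following sharp form holds.

\textit{Conjecture.} If $L\subset\R^n$ is stable, then $\Theta_L(t)\le\Theta_{\Z^n}(t)$ for all $t>0$.

By the Mellin transform, the conjecture predicts that $\Z^n$ also maximizes the Epstein zeta function $\zeta_L(s)=\sum_{x\ne0}|x|^{-2s}$ and its continuation. Eisenberg, Regev and Stephens-Davidowitz \cite{ERS} proved this for $s>n/2$, where $\zeta_L(s)$ is a subharmonic function of $L$. In the critical strip $0<s<n/2$ the Laplace eigenvalue of $\zeta_L(s)$ has the opposite sign, and their argument does not apply. We settle the remaining range. Put $\xi_L(s)=\pi^{-s}\Gamma(s)\zeta_L(s)$.

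\begin{thm}\label{main}
Let $L\subset\R^n$ be a stable lattice that is not isometric to $\Z^n$. Then the entire function $\xi_L-\xi_{\Z^n}$ is negative on the whole real line. In particular, $\zeta_L(s)<\zeta_{\Z^n}(s)$ for all $s>0$ with $s\ne n/2$.
\end{thm}

\begin{cor}\label{height}
Among the flat tori $\R^n/L$ with $L$ stable, $\R^n/\Z^n$ is the only one with the smallest regularized determinant of the Laplacian, that is, with the largest height.
\end{cor}

The opposite problem of minimizing $\zeta_L(s)$ and the height was studied by Sarnak and Str\"ombergsson \cite{SS}. Among rectangular lattices $\Z^n$ is the minimizer \cite{LT,FR}. The conjecture itself was proved in \cite{RS} for $t\ge(n+2)/2$ and in the dual range. It is also known for unimodular lattices of rank at most $32$ \cite{K} and for extremal ones \cite{SDS}. Another proof of the reverse Minkowski theorem is given in \cite{LRR}. We do not prove the conjecture in general, only its Mellin transform.

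As in \cite{RS,ERS}, we use the reduction of Shapira and Weiss \cite{SW} to local maxima. Theta functions do have local maxima \cite{H}, so we have to estimate their values. The main tool is a lower bound for the second moment of a discrete Gaussian (Proposition \ref{moment}). It comes from a second variation formula for paths of quadratic forms, whose sign is controlled by the correlation inequality of \cite{RSG}. After recalling the definitions in Section 2, we prove this bound in Section 3. The proof of Theorem \ref{main} then splits into two cases. For $n\le48$ we compare the theta functions at every $t$ (Section 4). For $n\ge49$ we show that a loss at large $t$ outweighs any possible gain elsewhere (Section 5).

\section{Preliminaries}

For symmetric matrices we write $A[x]=x^TAx$, and $A\preceq B$ if $B-A$ is positive semidefinite. Scalars are identified with multiples of $I$, and functions are applied to symmetric matrices through their eigenvalues. The Hilbert--Schmidt norm of a matrix $A$ is $|A|$.

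\subsection{The theta function}
Let $L\subset\R^n$ be a lattice and let $Q\succ0$. Put
$$\Theta_L(Q)=\sum_{x\in L}e^{-Q[x]},\qquad F_L=\log\Theta_L,\qquad \theta=\Theta_\Z,\qquad f=\log\theta.$$
Poisson summation gives
\begin{equation}\label{poisson}
\Theta_L(Q)=\pi^{n/2}(\det L)^{-1}(\det Q)^{-1/2}\,\Theta_{L^*}(\pi^2Q^{-1}).
\end{equation}
The \emph{discrete Gaussian} on $L$ with parameter $Q$ is the random vector $X$ that takes the value $x$ with probability $e^{-Q[x]}/\Theta_L(Q)$. By Poisson summation again, $\sum_{x\in L}e^{-Q[x+w]}$ is largest at $w=0$. Its Hessian at $0$ gives the standard bound (see \cite{B})
\begin{equation}\label{subg}
\E XX^T\preceq(2Q)^{-1}.
\end{equation}

\subsection{Stable lattices}
For a primitive sublattice $L'\subset L$, the quotient $L/L'$ is the projection of $L$ orthogonally to $L'$.

\begin{prop}\label{stable}
\begin{itemize}
\item[i)] The stable lattices of rank $n$ form a compact set. Duals and orthogonal sums of stable lattices are stable.
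\item[ii)] If $L$ lies on the boundary of this set in the space of lattices of determinant $1$, then it has a primitive sublattice $0\ne L'\ne L$ with $L'$ and $L/L'$ stable.
\item[iii)] For every lattice $L$ and primitive $L'\subset L$ we have $\Theta_L(t)\le\Theta_{L'}(t)\Theta_{L/L'}(t)$, with equality only if $L'$ is an orthogonal summand.
\item[iv)] Every lattice has a filtration by primitive sublattices with successive quotients $\sqrt{a_j}\,M_j$, where the $M_j$ are stable and the $a_j$ increase.
\item[v)] If $L$ is stable of rank $n$, then $F_L(t)\le nf(t)$ for $t\ge(n+2)/2$, and hence by \eqref{poisson} also for $t\le2\pi^2/(n+2)$.
\end{itemize}
\end{prop}
\begin{proof}
These statements are proved in \cite{RS}. For v) see also \cite[Section 1.2]{ERS}.
\end{proof}

\subsection{The Epstein zeta function}
For $s\in\R$ and $r>0$ let
$$\phi_s(r)=\int_1^\infty e^{-\pi ry}y^{s-1}\,dy .$$
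Then
\begin{equation}\label{phi}
\phi_s'=-\pi\phi_{s+1},\qquad \pi r\phi_{s+1}(r)=s\phi_s(r)+e^{-\pi r},\qquad\phi_{s+1}^2\le\phi_s\phi_{s+2}.
\end{equation}
Let $\det L=1$ and $s'=n/2-s$. The continuation of $\xi_L$ is given by
\begin{equation}\label{ewald}
\xi_L(s)+\frac1s+\frac1{s'}=\sum_{w\in L\setminus0}\phi_s(|w|^2)+\sum_{w\in L^*\setminus0}\phi_{s'}(|w|^2),
\end{equation}
see \cite{SS}. Hence $\xi_L(s)=\xi_{L^*}(s')$, and for all real $s$
\begin{equation}\label{mellin}
(\xi_L-\xi_{\Z^n})(s)=\int_0^\infty\bigl(\Theta_L(\pi y)-\theta(\pi y)^n\bigr)y^{s-1}\,dy.
\end{equation}
The height of $\R^n/L$ is the derivative of $(2\pi)^{-2s}\zeta_{L^*}(s)$ at $s=0$. It equals minus the logarithm of the regularized determinant. The heights of $\R^n/L$ and $\R^n/\Z^n$ differ by $(\xi_{L^*}-\xi_{\Z^n})(0)$, so Corollary \ref{height} follows from Theorem \ref{main}.

\section{Auxiliary results}

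Throughout, $q=e^{-u}$ and $m$ is the discrete Gaussian on $\Z$ with parameter $u$. We put
$$v(u)=\E m^2=-f'(u),\qquad\mu(u)=\E|m|.$$

\begin{lem}\label{one}
\begin{itemize}
\item[i)] The function $\sigma(u)=2uv(u)$ is strictly decreasing, and $\sigma(u)+\sigma(\pi^2/u)=1$. In particular $x\mapsto f(e^x)$ is convex.
\item[ii)] If $u\ge1$, then $2q(1-q)\le f(u)\le2q$. If $u\ge3$, then $v\le\E m^4\le2q$ and $\theta\cdot(v-\mu)\le4.01q^4$.
\item[iii)] We have $v/\mu\le\coth(3u/2)$. If $u\le3.1$, then $u(v/\mu)^2<\pi$.
\end{itemize}
\end{lem}
\begin{proof}
The identity in i) is the logarithmic derivative of \eqref{poisson}. Since $m$ is an integer,
\begin{equation}\label{vprime}
-v'=\Var(m^2)\ge v(1-v).
\end{equation}
For $u\ge\pi$ we have $v\le v(\pi)=1/(4\pi)$, so $\sigma'<0$ there. The identity gives the same for $u\le\pi$. Part ii) is read off from $\theta=1+2q+2q^4+2q^9+\cdots$.

The ratio $v/\mu$ is the mean of $j\ge1$ under the weights $jq^{j^2}$. Since $q^{j^2-3j}$ is nonincreasing, it is at most the mean under the weights $jq^{3j}$, which is $\coth(3u/2)$. The derivative of $u\coth^2(3u/2)$ has the sign of $\sinh3u-6u$, so this function first decreases and then increases. It is less than $\pi$ at $u=0.16$ and at $u=3.1$. For $u\le0.16$ we use
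$$v\le\frac1{2u},\qquad\theta\le1+\sqrt{\frac\pi u},\qquad\sum_{j\ge1}jq^{j^2}\ge\frac1{2u}-\frac1{\sqrt{2eu}}.$$
They give $\sqrt u\,v/\mu\le(\sqrt u+\sqrt\pi)/(2-2\sqrt{2u/e})<1.66<\sqrt\pi$.
\end{proof}

The next lemma rests on the positivity of the fourth cumulant of a discrete Gaussian \cite{RSG}. We include the short proof, which duplicates the variables in the manner of Ginibre \cite{G}.

\begin{lem}\label{cum}
Let $X,V\in\R^k$ be linear images of the same discrete Gaussian. Then
$$\Var\langle X,V\rangle\le\Cov(|X|^2,|V|^2)+\tr(\E XX^T\,\E VV^T)-|\E XV^T|^2.$$
\end{lem}
\begin{proof}
Let $G,G'$ be independent copies of the discrete Gaussian, on a lattice $\Gamma$. The vectors $G+G'$ and $G-G'$ lie in the same class modulo $2\Gamma$. Given this class, they are independent and identically distributed. So for every symmetric matrix $a$,
$$0\le\Cov(a[G+G'],a[G-G'])=2\sum_{i,j,l,p} a_{ij}a_{lp}\,\kappa(G_i,G_j,G_l,G_p),$$
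where $\kappa$ is the joint cumulant. We apply this to the quadratic forms $X_iV_j-X_jV_i$ and sum over $i,j$. As $\kappa$ is symmetric, we get $\kappa_1\le\kappa_2$, where
$$\kappa_1=\sum_{i,j}\kappa(X_i,V_i,X_j,V_j),\qquad\kappa_2=\sum_{i,j}\kappa(X_i,X_i,V_j,V_j).$$
With $S=\E XV^T$ we have
\begin{align*}
\Var\langle X,V\rangle&=\kappa_1+\tr(\E XX^T\,\E VV^T)+\tr S^2,\\
\Cov(|X|^2,|V|^2)&=\kappa_2+2|S|^2 .
\end{align*}
It remains to note that $\tr S^2\le|S|^2$.
\end{proof}

\subsection{A lower bound for the second moment}
In this subsection $\Lambda\subset\R^k$ is any lattice, $\Delta=(\det\Lambda)^{1/k}$, and $Y$ is the discrete Gaussian on $\Lambda$ with a scalar parameter $t>0$. Our aim is the following statement.

\begin{prop}\label{moment}
Let $u>0$ and $g(r)=\theta(u+r)/\theta(u)$. Let $D$ be a Borel function with $0\le D\le kq/5$, and assume that $D=0$ or $u\ge3$. Suppose that for all $K\succ0$
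\begin{equation}\label{hyp}
\E e^{-K[Y]}\le e^{-D(z)}\det g(K),\qquad\text{where }z=2q\tr e^{-K}.
\end{equation}
Then
$$\frac1k\E|Y|^2\ge\Delta\left(\mu(u)+\frac{0.32}{q\,\theta(u)k^2}\int_0^{2kq}D(z)\,dz\right).$$
\end{prop}

We prepare the proof with three lemmas. For $b\in\R$ and $C\succ0$ let
$$Z(b,C)=\sum_{x\in\Lambda^*}e^{-C[x]}\,\E e^{2\pi ib\langle x,Y\rangle}.$$
This function has period $1$ in $b$. Put $\alpha=\pi^2/t$. Poisson summation in $Y$ and in $x$, respectively, gives
\begin{align}
Z(b,C)&=\Theta_{\Lambda^*}(\alpha)^{-1}\sum_{x,x'\in\Lambda^*}e^{-C[x]-\alpha|x'-bx|^2},\label{Z1}\\
Z(b,C)&=\Delta^k\det(\pi C^{-1})^{1/2}\;\E\sum_{y\in\Lambda}e^{-\pi^2C^{-1}[y-bY]}.\label{Z2}
\end{align}
If $c_1,\dots,c_k$ are the eigenvalues of $C$, then
\begin{equation}\label{Z3}
1\le Z(b,C)\le Z(0,C)\le B\prod_i(1+c_i^{-1/2})
\end{equation}
with $B$ depending only on $\Lambda$. The last bound holds because any unit cube contains a bounded number of points of $\Lambda^*$.

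Let $(X,X')$ have the distribution given by the terms of \eqref{Z1}, and let $U=X'-bX$. Then $(X,U)$ is a discrete Gaussian with parameter $\mathrm{diag}(C,\alpha I)$. By \eqref{subg},
$$N(b,C):=2\alpha I-4\alpha^2\,\E UU^T\succeq0.$$
As $T\to\infty$, the law at $C=TI$ concentrates on $X=0$. Differentiating \eqref{poisson} therefore shows that
\begin{equation}\label{Nlim}
N(b,TI)\longrightarrow4\pi^2\,\E YY^T\quad\text{uniformly in }b.
\end{equation}

By a \emph{path} we mean a smooth family $C(\tau)\succ0$ with $\dot C\succ0$. Its \emph{$b$-length} is $\int(Z(b,C)\det\dot C)^{1/k}d\tau$. A \emph{$b$-geodesic} is a path on $[0,1]$ such that $W=\dot C^{-1}$ satisfies
\begin{equation}\label{geo}
\dot W=-\E XX^T.
\end{equation}
This is the Euler--Lagrange equation of $\mathcal L=\log Z(b,C)+\log\det\dot C$. Along a geodesic $\mathcal L$ is constant, so the length is $e^{\mathcal L/k}$.

Geodesics are real analytic. By Rellich's theorem they have analytic eigenvalues $c_i(\tau)$ and an analytic orthonormal eigenbasis. In this basis the $\dot c_i$ are the diagonal entries of $\dot C$, so Hadamard's inequality gives
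\begin{equation}\label{had}
\det\dot C\le\prod_i\dot c_i.
\end{equation}

\begin{lem}\label{index}
Let $C$ be a $b$-geodesic, $J(\tau)$ a smooth family of symmetric matrices and $\beta\in\R$. Let $\mathcal L'$ and $\mathcal L''$ be the first two derivatives at $\epsilon=0$ of $\mathcal L$ along $(b+\epsilon\beta,C+\epsilon J)$. Put
$$V=2\alpha\beta U-JX,\qquad R=W^{1/2}\dot JW^{1/2}+W^{-1/2}\,\E(XV^T)\,W^{1/2}.$$
Then $\mathcal L'=\tr R$ and
$$\mathcal L''\le\frac{d}{d\tau}\Bigl(2\alpha\beta^2\tr W-\E\,W[V]\Bigr)-|R|^2.$$
\end{lem}
\begin{proof}
Write $R=P+S$ for the two terms defining $R$. The exponent in \eqref{Z1} has first derivative $\langle X,V\rangle$ and second derivative $-2\alpha\beta^2|X|^2$. Hence $\mathcal L'=\tr S+\tr P$, and by \eqref{geo}
$$\mathcal L''=\Var\langle X,V\rangle+2\alpha\beta^2\tr\dot W-|P|^2.$$
Differentiating $W$, the distribution and $V$ in turn, we find
$$\frac d{d\tau}\E\,W[V]=-\tr(\E XX^T\,\E VV^T)-\Cov(W^{-1}[X],W[V])-2\tr PS.$$
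So Lemma \ref{cum}, applied to $W^{-1/2}X$ and $W^{1/2}V$, says that
$$\Var\langle X,V\rangle\le-\frac d{d\tau}\E\,W[V]-2\tr PS-|S|^2.$$
Since $P$ is symmetric, $|R|^2=|P|^2+2\tr PS+|S|^2$, and the bound follows.
\end{proof}

\begin{lem}\label{exist}
Let $0\prec C_0\prec TI$. There is exactly one $b$-geodesic from $C_0$ to $TI$, and it depends smoothly on $(b,C_0)$. Let $d_b(C_0)$ be its length and put $\widehat W=d_b(C_0)\,W$. Then
\begin{equation}\label{grad}
\det\widehat W=Z,\qquad\widehat W(0)\succeq\widehat W(1),\qquad k\,\nabla d_b(C_0)=-\widehat W(0).
\end{equation}
Every path from $C_0$ to $C_1\prec TI$ has $b$-length at most $d_b(C_0)-d_b(C_1)$. Every path from $C_0$ to $TI$ has $b$-length at most $d_b(C_0)$.
\end{lem}
\begin{proof}
For $S\succ0$ we solve \eqref{geo} backwards from $C(1)=TI$, $\dot C(1)=S$. Let $\mathcal U$ be the open set of those $S$ for which the solution is a path on all of $[0,1]$. Since $W$ decreases, we have $\dot C\preceq S$. So $\mathcal U$ contains the convex set $\mathcal V=\{C:0\prec C\prec TI\}$. By rescaling time, $\mathcal U$ is also closed under multiplication by numbers in $(0,1]$. Thus $\mathcal U$ is connected. Consider the map $\mathcal U\to\mathcal V$, $S\mapsto C(0)$.

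This map is a local diffeomorphism. Indeed, a vector in the kernel of its derivative gives a solution $J$ of the linearized equation with $J(0)=J(1)=0$. Pairing that equation with $J$ shows that $\int_0^1\mathcal L''d\tau=0$ for $\beta=0$. Lemma \ref{index} then forces $R=0$, which means $W\dot J=\E(XX^T)J$. Hence $J=0$.

The map is also proper. If $C(0)$ stays in a compact subset of $\mathcal V$, then the whole path stays in a compact set of positive matrices. So $\E XX^T\preceq B'$ for a constant $B'$, and
$$\int_0^1(S^{-1}+B'\tau)^{-1}d\tau\preceq TI-C(0)\preceq S.$$
Thus $S$ and $S^{-1}$ are bounded, and the solutions $(C,W)$ stay in a compact set.

A proper local diffeomorphism from a connected set to a convex set is a diffeomorphism. Smooth dependence on $b$ follows from the implicit function theorem. The first two statements in \eqref{grad} follow from $d_b=e^{\mathcal L/k}$ and \eqref{geo}. The third is the first variation formula for $\int_0^1\mathcal L\,d\tau$. Along any path, \eqref{grad} and the inequality of arithmetic and geometric means give
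$$-\frac d{d\tau}d_b(C(\tau))\ge(Z\det\dot C)^{1/k}.$$
Integrating this proves the last two claims.
\end{proof}

\begin{lem}\label{concave}
Let $\epsilon>0$. If $T$ is large enough, then for all $0\prec C_0\preceq I$ and $0\le b\le1$ we have $\widehat W(1)\succeq\frac12I$ and
$$d_0(C_0)-d_b(C_0)\le2\pi^2b\Bigl(\frac1k\E|Y|^2+\epsilon\Bigr).$$
\end{lem}
\begin{proof}
We first show that $\widehat W(1)\to I$ uniformly as $T\to\infty$. By \eqref{Z3}, \eqref{had} and H\"older's inequality, the initial part of the geodesic on which $\min c_i\le\sqrt T$ has length $O(T^{1-1/(2k)})$. On the remaining part $Z=1+o(1)$. Hence $d_b(C_0)\le(1+o(1))T$. From $(T-1)I\preceq\dot C(1)$ we get $\widehat W(1)\preceq(1+o(1))I$. Since $\det\widehat W(1)\ge1$, the claim follows.

Now fix $C_0$ and let $a(b)=k\log d_b(C_0)=\int_0^1\mathcal L\,d\tau$. We apply Lemma \ref{index} with $\beta=1$ and $J=\partial_bC$, which vanishes at both ends. The terms of $a''$ that contain $\partial_b^2C$ cancel by \eqref{geo}. So $a'=\int\tr R$ and $a''=\int\mathcal L''$. Since $\int|R|^2\ge a'^2/k$, we obtain
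$$a''+\frac{a'^2}k\le\tr W(1)N(b,TI)-\tr W(0)N(b,C_0).$$
The last trace is nonnegative. Multiplying by $d_b/k$ and using \eqref{Nlim}, we get
$$\partial_b^2d_b(C_0)\le\frac1k\tr\widehat W(1)N(b,TI)\le4\pi^2\Bigl(\frac1k\E|Y|^2+\epsilon\Bigr).$$
The lemma follows because $d_1=d_0$ by periodicity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moment}]
Fix $\epsilon$ and $T$ as in Lemma \ref{concave}, and let $b\to0^+$. Put $C_0=b^4I$ and $\eta=b^{1/(k+1)}$. Follow the $b$-geodesic from $C_0$ until its largest eigenvalue equals $\eta$. Let $C_1$ be the end point of this arc and $\ell$ its $b$-length. The rest of the geodesic has $b$-length at most its $0$-length, hence at most $d_0(C_1)$. So
\begin{equation}\label{arc}
d_0(C_0)-d_0(C_1)-\ell\le2\pi^2b\Bigl(\frac1k\E|Y|^2+\epsilon\Bigr).
\end{equation}

By \eqref{grad} we have $d_0(C_0)-d_0(C_1)\ge(\eta-b^4)/(2k)$, so $\ell\gg\eta$. On the other hand $\ell\ll(\det C_1)^{1/(2k)}$ by \eqref{Z3} and \eqref{had}. Thus every eigenvalue of $C_1$ is $\gg\eta^{k+1}=b$. Consequently, along the arc each of the numbers $r_i=\pi^2b^2/c_i$ decreases from $\pi^2b^{-2}$ to $O(b)$. Put $z_i=2qe^{-r_i}$ and $z=\sum z_i$, and define the following integrals over the arc:
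$$H_i=\int\sqrt{\pi/c_i}\,dc_i,\qquad G_i=\int g(r_i)e^{-D(z)/k}\sqrt{\pi/c_i}\,dc_i.$$

Join $C_0$ to $C_1$ by the path on which $C^{1/2}$ is linear, and keep only the term $y=0$ of \eqref{Z2}. Lemma \ref{exist} gives
$$d_0(C_0)-d_0(C_1)\ge\Delta\prod_iH_i^{1/k}.$$

On the arc, the terms with $y\ne0$ contribute $O(b^2)$ to the expectation in \eqref{Z2}. Indeed, their sum is always bounded. It is exponentially small in $1/\eta$ unless $|bY|$ exceeds half the length of a shortest vector of $\Lambda$, and this event has probability $O(b^2)$. The term $y=0$ is at least the probability that $Y=0$. So \eqref{hyp} with $K=\pi^2b^2C^{-1}$, together with \eqref{had} and H\"older's inequality, gives
$$\ell\le\Delta\prod_iG_i^{1/k}+O(b^2).$$
The geometric mean is superadditive. Hence the left side of \eqref{arc} is at least $\Delta\prod(H_i-G_i)^{1/k}-O(b^2)$.

Changing variables, we have
$$\frac{H_i-G_i}{2\pi^2b}=\frac1{2\sqrt\pi}\int\Bigl(1-g(r_i)+g(r_i)\bigl(1-e^{-D(z)/k}\bigr)\Bigr)r_i^{-3/2}\,|dr_i|.$$
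Since $g(r)=\E e^{-rm^2}$ and $\int_0^\infty(1-e^{-rm^2})r^{-3/2}dr=2\sqrt\pi\,|m|$, the contribution of $1-g$ tends to $\mu$. For the other term we use
$$g\ge1/\theta,\qquad1-e^{-D/k}\ge0.995\,D/k,\qquad r^{-3/2}\ge(2e/3)^{3/2}e^{-r}.$$
Its contribution is then at least
$$\gamma_i:=\frac{0.34}{q\theta k}\int D(z)\,dz_i.$$
We have $\gamma_i\le0.068\cdot2q/\theta\le0.068\mu$, so $\log(1+\gamma_i/\mu)\ge0.96\gamma_i/\mu$. Therefore
$$\prod_i(\mu+\gamma_i)^{1/k}\ge\mu+\frac{0.96}k\sum_i\gamma_i\ge\mu+\frac{0.32}{q\theta k^2}\int_0^{2kq}D(z)\,dz-o(1).$$
We insert this in \eqref{arc}, divide by $2\pi^2b$, and let first $b$ and then $\epsilon$ tend to $0$.
\end{proof}

\subsection{Comparison with the theta function of $\Z$}
Fix $n$, and let $\mathcal S_n$ be the set of stable lattices of rank between $1$ and $n$.

\begin{lem}\label{touch}
Let $t_0\ge0$. Let $h$ be a positive smooth convex function on $(t_0,\infty)$ with $h'>0$, such that $x\mapsto f(h(e^x))$ is convex. Assume that
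\begin{equation}\label{bound}
F_M(t)\le\rk(M)\,f(h(t))\qquad\text{for all }M\in\mathcal S_n,\ t>t_0.
\end{equation}
\begin{itemize}
\item[i)] For $L\in\mathcal S_n$ and $Q\succ t_0$ we have $F_L(Q)\le\tr f(h(Q))$.
\item[ii)] If \eqref{bound} is an equality for some $L$ and $t$, then $u=h(t)$ satisfies $h'(t)\ge(\mu(u)/v(u))^2$.
\end{itemize}
\end{lem}
\begin{proof}
Let $k=\rk L$ and let $p_1\le\dots\le p_k$ be the eigenvalues of $Q$. Apply Proposition \ref{stable} iv) to $Q^{1/2}L$, and list the scales as $a_1\le\dots\le a_k$, each repeated according to the rank of its quotient. Since $L$ is stable, a sublattice of rank $j$ of $Q^{1/2}L$ has squared determinant at least $p_1\cdots p_j$. So
$$\sum_{i\le j}\log a_i\ge\sum_{i\le j}\log p_i$$
at the ranks $j$ occurring in the filtration, with equality for $j=k$. Between these ranks the left side is linear in $j$ and the right side is convex, so the inequality holds for all $j$. Thus $(\log p_i)$ majorizes $(\log a_i)$, and in particular $a_1>t_0$. Proposition \ref{stable} iii) and Karamata's inequality give
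$$F_L(Q)\le\sum f(h(a_i))\le\sum f(h(p_i)).$$

For ii), let $Y$ be the discrete Gaussian on $L$ with parameter $t$, divided by $\sqrt{h'(t)}$. Both sides of \eqref{bound} have the same derivative at $t$, so $\E|Y|^2=kv(u)$. By convexity $h(t+r/h'(t))\ge u+r$, so i) implies \eqref{hyp} with $D=0$. Proposition \ref{moment} gives $v(u)\ge h'(t)^{-1/2}\mu(u)$.
\end{proof}

Let $\lambda$ be the least number $\ge1$ such that
\begin{equation}\label{lambda}
F_M(t)\le\rk(M)\,f(t/\lambda)\qquad\text{for all }M\in\mathcal S_n,\ t>0.
\end{equation}
By Proposition \ref{stable} i) and v), only a compact set of pairs $(M,t)$ has to be considered. So $\lambda$ exists, and if $\lambda>1$, then equality holds for some pair.

\begin{lem}\label{lam}
We have $\lambda<1.0004$. If $\lambda>1$, then $t/\lambda\ge3.14$ whenever equality holds in \eqref{lambda}.
\end{lem}
\begin{proof}
Let $\lambda>1$, and let equality hold for $(L,t)$ with $\rk L=k$. Put $u=t/\lambda$ and $t^*=\pi^2/t$. By \eqref{poisson} we have $F_{L^*}(t^*)=kf(\lambda t^*)+\frac k2\log\lambda$. So \eqref{lambda} for $L^*$ gives
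$$\log\lambda\le2f(t^*/\lambda)-2f(\lambda t^*)=\int_{-\log\lambda}^{\log\lambda}\sigma(t^*e^x)\,dx.$$
By Lemma \ref{one} i), the integral is strictly decreasing in $t^*$ and equals $\log\lambda$ at $t^*=\pi$. Hence $t\ge\pi$.

Lemma \ref{touch} gives $\lambda\le(v(u)/\mu(u))^2$, so $u(v/\mu)^2\ge\pi$. By Lemma \ref{one} iii) we get $u>3.1$ and then $\lambda\le\coth^2(4.65)<1.0004$. Finally $u\ge\pi/\lambda>3.14$.
\end{proof}

\begin{prop}\label{near}
For every stable lattice $M$ and every $t\ge\pi$ we have $F_M(t)\le\rk(M)\,f(t-0.005)$.
\end{prop}
\begin{proof}
For $0\le\epsilon\le0.0004$ and $t\ge\pi$ let
$$h_\epsilon(t)=(1-\epsilon)t-0.005+0.01/t.$$
Then $0.998t\le h_\epsilon<t$, $h_\epsilon'\ge0.99$ and $0<h_\epsilon''<0.001$. By \eqref{vprime}, the logarithmic derivative of $th_\epsilon'(t)v(h_\epsilon(t))$ is at most $1/\pi+0.002-0.99\cdot0.9<0$. So $f(h_\epsilon(e^x))$ is convex.

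By Lemma \ref{lam}, the bound \eqref{bound} with $h=h_\epsilon$ holds on $[\pi,\infty)$ for $\epsilon=0.0004$. Take the least $\epsilon$ for which it holds. It is strict for large $t$ by Proposition \ref{stable} v), and at $t=\pi$ because $h_\epsilon(\pi)<\pi/1.0004$. So if $\epsilon>0$, then by compactness there is equality at some $t>\pi$. Lemma \ref{touch} and Lemma \ref{one} iii) then give
$$1-0.01/t^2\ge h_\epsilon'(t)\ge\tanh^2(3h_\epsilon(t)/2)\ge1-4e^{-2.99t}.$$
This is impossible, since $4t^2e^{-2.99t}<0.004$ for $t\ge\pi$. Hence $\epsilon=0$.
\end{proof}

\section{Case 1: $n\le48$}

\begin{prop}\label{small}
Let $L$ be stable of rank $n\le48$. Then $\Theta_L(t)\le\theta(t)^n$ for all $t>0$. The two functions are identical only if $L\cong\Z^n$.
\end{prop}

By \eqref{mellin}, this gives Theorem \ref{main} for $n\le48$.

Suppose that $\lambda>1$ in \eqref{lambda} for $n=48$. Choose a pair $(L,t)$ with equality for which $k=\rk L$ is minimal. Put $\Lambda=\sqrt\lambda\,L$ and $u=t/\lambda\ge3.14$. By Lemma \ref{touch} i),
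\begin{equation}\label{dom}
F_\Lambda(u)=kf(u),\qquad F_\Lambda(Q)\le\tr f(Q)\quad\text{for all }Q\succ0.
\end{equation}
Since $t>3$, Proposition \ref{stable} v) shows that $k\ge5$. Put $c=1.1$ if $k\le36$ and $c=1.5$ if $k\ge37$. We first bound the minimum of $\Lambda$.

\begin{lem}\label{min}
Every nonzero $x\in\Lambda$ satisfies $|x|^2\ge1+c/u$.
\end{lem}
\begin{proof}
By minimality of $k$ and Proposition \ref{stable} ii) and iii), $L$ is an interior point of the set of stable lattices. Let $A$ be the orthogonal projection onto $\R x$. For small $\epsilon$ the lattice $e^{\epsilon(A-I/k)/2}L$ is stable, so
$$F_\Lambda(ue^{\epsilon A})\le kf(ue^{\epsilon/k}),$$
with equality at $\epsilon=0$. Let $Y$ be the discrete Gaussian on $\Lambda$ with parameter $u$. Put $a=|x|$ and $p=\langle Y,x\rangle/a$. Comparing first and second derivatives, we get $\E p^2=v$ and
$$\E p^4\le\Bigl(1-\frac1k\Bigr)\Bigl(v^2+\frac vu\Bigr)+\frac1k\E m^4.$$

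For a lower bound we translate the sum over $\Lambda$ by $x$, average over $\pm p$, and apply Jensen's inequality:
\begin{align*}
\E p^4&=2e^{-ua^2}\,\E\bigl((a+p)_+^4e^{-2uap}\bigr)\\
&\ge2e^{-ua^2}\,\E(a^2-p^2)_+^2\ge2e^{-ua^2}(a^2-v)^2.
\end{align*}
Write $a^2=1+\eta$, where $\eta\ge0$ by stability. With Lemma \ref{one} ii) we obtain
$$e^{-u\eta}(1+\eta-2q)^2\le\Bigl(1-\frac1k\Bigr)\Bigl(2q+\frac1u\Bigr)+\frac1k.$$
The left side decreases in $\eta\ge0$, and $2q\le0.272/u$. So $\eta\le c/u$ would imply
$$e^{-c}\Bigl(1+\frac{c-0.272}u\Bigr)^2-\Bigl(1-\frac1k\Bigr)\frac{1.272}u-\frac1k\le0.$$
For $u\ge3.14$ this expression increases with $u$ and with $k$. At $u=3.14$ it exceeds $0.531-0.525$ for $(c,k)=(1.1,5)$, and it exceeds $0.431-0.422$ for $(c,k)=(1.5,37)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
We continue to assume that $\lambda>1$. Define $\rho$ by $e^{-\rho}=z_0:=4.8q$. Then $u/2\le\rho\le u-1$. Let $Q=u+K$ with $K\succ0$, and let $z=2\tr e^{-Q}$. By Lemma \ref{min}, \eqref{dom} and Lemma \ref{one} ii),
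$$F_\Lambda(Q)\le\Theta_\Lambda(Q)-1\le e^{-\rho(1+c/u)}\bigl(\Theta_\Lambda(Q-\rho)-1\bigr)\le\omega z_0(e^{z/z_0}-1),$$
where $\omega=e^{-c/2}$. On the other hand $\tr f(Q)\ge0.956z$. Therefore \eqref{hyp} holds with
$$D(z)=\bigl(0.956z-\omega z_0(e^{z/z_0}-1)\bigr)_+\quad\text{for }z\le z_0,$$
and $D(z)=0$ for $z>z_0$. For both values of $c$ we have
$$D\le z_0(0.956-\omega)^2/(2\omega)\le kq/5.$$
Also $z_0\le2kq$, so
$$\int_0^{2kq}D(z)\,dz\ge23.04\,q^2\bigl(0.478-\omega(e-2)\bigr).$$

Now $\E|Y|^2=kv$ and $\det\Lambda>1$. By Proposition \ref{moment} and Lemma \ref{one} ii), the same integral is at most $12.6k^2q^5$. Since $q^3<8.12\cdot10^{-5}$, it follows that
$$k^2\ge22500\bigl(0.478-\omega(e-2)\bigr).$$
For $k\le36$ the bracket exceeds $0.063$, which gives $k>37$. For $k\ge37$ it exceeds $0.138$, which gives $k>55$. Both are impossible, so $\lambda=1$.

Finally, if $\Theta_L=\theta^n$, then $L$ has $n$ pairs of unit vectors. They are mutually orthogonal by stability, so $L\cong\Z^n$.
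\end{proof}

\section{Case 2: $n\ge49$}

By the functional equation we may assume that $s\ge n/4$. Then $s>12$ and $s'=n/2-s\le s$. The set of stable lattices is compact, so it suffices to prove the following.

\begin{prop}\label{large}
If $L$ maximizes $(\xi_L-\xi_{\Z^n})(s)$ among the stable lattices of rank $n$, then $L\cong\Z^n$.
\end{prop}

Let $L$ be a maximizer that is not isometric to $\Z^n$. Its indecomposable orthogonal summands are stable. By \eqref{mellin} and Proposition \ref{small}, none of them has rank between $2$ and $48$. By Proposition \ref{stable} ii) and iii), none of them is a boundary point of the set of stable lattices. Hence
$$L=\Z^{n-k}\oplus M,$$
where $k=\rk M>0$, and every indecomposable summand of $M$ has rank at least $49$ and is an interior point.

In this section $u=\pi y$, $q=e^{-u}$ and $\Gamma_s=\pi^{-s}\Gamma(s)$. Note that $\Gamma_s>43$. By Proposition \ref{near} and Lemma \ref{one} ii), every $M'\in\mathcal S_n$ satisfies
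\begin{equation}\label{up}
\Theta_{M'}(u)\le\theta(u-0.005)^{\rk M'}\le e^{2.011q\rk M'}\le e^{8.05sq}\qquad(y\ge1).
\end{equation}
The proof of Proposition \ref{large} needs two lemmas.

\begin{lem}\label{int}
We have
$$\int_1^\infty q\,e^{8.05sq}y^{s-1}\,dy\le1.09\,\Gamma_s.$$
Moreover, for $M'\in\mathcal S_n$, with sums over the nonzero $w\in M'$,
$$\sum\phi_s(|w|^2)\le8.8\,s\Gamma_s,\qquad\sum\pi|w|^2\phi_{s+1}(|w|^2)\le8.82\,s^2\Gamma_s.$$
\end{lem}
\begin{proof}
Expand the exponential, and use $q^{j+1}\le q^3e^{-\pi(j-2)}$ for $j\ge2$. Since $8.05e^{-\pi}<0.348$, the integral is at most
$$\Gamma_s\bigl(1+8.05s\,2^{-s}+e^{2\pi+0.348s}\,3^{-s}\bigr).$$
The bracket decreases for $s\ge12$ and is less than $1.09$ at $s=12$.

The first sum equals $\int_1^\infty(\Theta_{M'}(u)-1)y^{s-1}dy$. Its bound follows from \eqref{up} and $e^x-1\le xe^x$. By \eqref{phi}, the second sum is $s$ times the first plus $\Theta_{M'}(\pi)-1$. Finally $\Theta_{M'}(\pi)\le e^{0.348s}\le0.02s^2\Gamma_s$.
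\end{proof}

\begin{lem}\label{gap}
Every nonzero $x\in M$ satisfies $|x|^2\ge1+0.46/s$.
\end{lem}
\begin{proof}
Let $x$ be a shortest vector of $M$ and put $r=|x|^2$. It lies in an indecomposable summand, of rank $j\ge49$. Let $\Pi$ be the orthogonal projection onto the span of this summand, and let $A=xx^T/r-\Pi/j$. Then $\tr A=0$ and
$$A^2\preceq cA+I/j,\qquad\text{where }c=1-2/j.$$
The lattice $e^{\epsilon A/2}L$ is stable for small $\epsilon$. So the right side of \eqref{ewald} has a local maximum at $\epsilon=0$. In the sums below $w$ is nonzero and each $\phi$ is evaluated at $|w|^2$. The first and second derivatives give
\begin{gather*}
\sum_{L}\phi_{s+1}A[w]=\sum_{L^*}\phi_{s'+1}A[w],\\
\sum_L\pi^2\phi_{s+2}A[w]^2\le\sum_L\pi\phi_{s+1}A^2[w]+\sum_{L^*}\pi\phi_{s'+1}A^2[w].
\end{gather*}
In the second line we have dropped a nonnegative sum over $L^*$ from the left side. Since $\phi_{s'+1}\le\phi_{s+1}$, Lemma \ref{int} for $L$ and $L^*$ yields
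$$\sum_L\bigl(\pi^2\phi_{s+2}A[w]^2-2c\pi\phi_{s+1}A[w]\bigr)\le\frac{17.64}j\,s^2\Gamma_s\le0.36\,s^2\Gamma_s.$$

Every term on the left is at least $-\phi_{s+1}^2/\phi_{s+2}\ge-\phi_s$. For $w=\pm x$ we have $A[w]=(1-1/j)r$ and $(1-1/j)^2>0.959$. By \eqref{phi}, each of these two terms is at least
$$\bigl(0.959(s+1)-2\bigr)\pi r\phi_{s+1}(r)\ge(0.959s-1.041)\,s\,\phi_s(r).$$
Applying Lemma \ref{int} to the other terms, we conclude that
$$\phi_s(r)\le\frac{8.8+0.36s}{1.918s-2.082}\,\Gamma_s\le0.627\,\Gamma_s.$$
But $\phi_s(r)\ge\Gamma_sr^{-s}-1/s$ and $1/s<0.002\,\Gamma_s$. Thus $r^{-s}<0.63$, and $r-1\ge\log r>0.46/s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
For $M'\in\{M,M^*\}$ put
$$\delta_{M'}(u)=\theta(u)^{n-k}\bigl(\Theta_{M'}(u)-\theta(u)^k\bigr).$$
By \eqref{ewald},
$$(\xi_L-\xi_{\Z^n})(s)=\int_1^\infty\delta_M(u)\,y^{s-1}dy+\int_1^\infty\delta_{M^*}(u)\,y^{s'-1}dy.$$

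We first bound the positive parts. By \eqref{up} and Lemma \ref{one} ii),
$$\delta_{M'}(u)\le\theta(u-0.005)^n\,k\bigl(f(u-0.005)-f(u)\bigr)\le0.0101\,kq\,e^{8.05sq}.$$
Since $s'\le s$, Lemma \ref{int} shows that the positive parts of the two integrands contribute at most $0.023\,k\Gamma_s$ in total.

Next let $u_1=0.6s$. Then $2.011ke^{-u_1}\le8.05se^{-0.6s}<0.073$, so \eqref{up} gives $\Theta_M(u_1)-1\le2.1ke^{-u_1}$. For $u\ge s$, Lemma \ref{gap} implies
$$\Theta_M(u)-1\le e^{-(1+0.46/s)(u-u_1)}\cdot2.1ke^{-u_1}\le2.1e^{-0.184}kq<1.75\,kq.$$
Since $\theta(u)^k-1\ge2kq$, we get $\delta_M(u)\le-0.25\,kq$ for $u\ge s$.

A random variable with a log-concave density exceeds its mean with probability at least $1/e$ (see \cite{LV}). For the gamma distribution with mean $s$ this says that $\int_{s/\pi}^\infty q\,y^{s-1}dy\ge\Gamma_s/e$. Therefore
$$(\xi_L-\xi_{\Z^n})(s)\le(0.023-0.25/e)\,k\Gamma_s<0.$$
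So $L$ is not a maximizer. This contradiction proves the proposition and completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
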